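\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem*{introA}{Corollary~\ref{cor:aperiodic}}
\newtheorem*{introB}{Theorem~\ref{thm:entropy}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}

\title{Block gluing subshifts of finite type without periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $d\geq 4$ we construct a block gluing subshift of finite type with no periodic points. In dimension $d\geq 5$ we prove that a sufficiently large real number is the entropy of a block gluing subshift of finite type if and only if it is upper semicomputable. In particular, the entropy can be noncomputable and the language undecidable. None of this can happen in dimension two. The examples have uniformly positive entropy, so they lie on the first level of the hierarchy of Barbieri and Garc\'ia-Ramos. Both constructions rest on a rigidity property of partitions of $\ZZ^d$ into boxes that end on one another.
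\end{abstract}

\section{Introduction}

A mixing $\ZZ$-subshift of finite type (SFT) has dense periodic points, and its entropy is the logarithm of an eigenvalue of an integer matrix. General SFTs in higher dimension behave very differently. Berger~\cite{Ber} built a nonempty $\ZZ^2$-SFT without periodic points. Hochman and Meyerovitch~\cite{HM} proved that every nonnegative upper semicomputable number is the entropy of a $\ZZ^2$-SFT. These examples are built over rigid hierarchical tilings, and much later work asks how much randomness or mixing must be assumed for such behaviour to disappear.

One scale of randomness comes from Blanchard's topological versions of K-systems~\cite{Bla}. Barbieri and Garc\'ia-Ramos~\cite{BG} arranged the systems with topological completely positive entropy in a hierarchy whose first level is uniformly positive entropy (UPE). Westrick~\cite{Wes} showed that $\ZZ^2$-SFTs reach every computable level. It is thus on the first level that one may hope for tame behaviour. A standard condition which places a subshift there is \emph{block gluing}, introduced by Boyle, Pavlov and Schraudner~\cite{BPS}: patterns on two boxes can be combined as soon as the boxes are a fixed distance apart.

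In dimension two this condition does remove the pathologies. A block gluing $\ZZ^2$-SFT has dense periodic points (see~\cite{BPS}, and~\cite{Lig} for the underlying argument), and Pavlov and Schraudner~\cite{PS} proved that its entropy is computable. The arguments use that the strip between two half-planes is one-dimensional. To our knowledge, neither statement has been decided in any dimension $d\geq3$. The closest counterexamples relax one of the hypotheses. Gangloff and Sablik~\cite{GS} obtained aperiodicity and noncomputable entropy in $\ZZ^2$-SFTs whose gluing distance grows linearly with the size of the boxes. Hochman~\cite{Hoc} built a strongly irreducible $\ZZ^2$-subshift without periodic points, which is not of finite type. We keep both hypotheses, and a single hyperplane is enough room for the gluing.

\begin{introA}
For every $d\geq4$ there is a nonempty $\ZZ^d$-SFT which is block gluing with gap $1$ and has no periodic points.
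\end{introA}

The construction starts from the obvious attempt. To glue two half-spaces we put between them a \emph{wall} that carries an aperiodic tiling. Later walls cut earlier ones, so finite walls have to be allowed, and the danger is a periodic arrangement of thin walls, each ending on another. We show that such an arrangement can only be thin in two directions: every configuration contains walls that are arbitrarily large in $d-2$ directions (Section~\ref{sec:walls}).

The same geometry lets a small box pass information to arbitrarily large ones, where that information can be checked. This determines the possible entropies above a threshold. Previously, a class of computable numbers was known to be realized for $d\geq3$~\cite{PS}.

\begin{introB}
For every $d\geq5$ there is a constant $h_0$ such that a number $h\geq h_0$ is the entropy of a block gluing $\ZZ^d$-SFT if and only if $h$ is upper semicomputable. The SFT can be chosen with gap $1$ and without periodic points.
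\end{introB}

In particular there are block gluing SFTs with noncomputable entropy and undecidable language. For strongly irreducible SFTs both are impossible in every dimension~\cite{HM}.

Some ingredients are borrowed. Lines ending on other lines are used to obtain block gluing in the wire shifts of~\cite{BPS}. Writing a real number in a Toeplitz word and turning it into entropy is the method of~\cite{HM}. The arrays of Section~\ref{sec:rulers} are in the spirit of Robinson's tiling~\cite{Rob}. Our results do not cover periodic points in dimension $3$, entropies in dimensions $3$ and $4$, or small entropies, and they leave open whether strongly irreducible SFTs have periodic points.

\section{Background}

We write $[d]=\{1,\dots,d\}$ and denote the standard basis of $\ZZ^d$ by $e_1,\dots,e_d$. An \textbf{interval} is a nonempty, possibly infinite, set of consecutive integers. A \textbf{box} is a product of $d$ intervals.

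\subsection{Subshifts and entropy}

A \textbf{subshift} is a closed shift-invariant set $X\subset\mathcal A^{\ZZ^d}$ with $\mathcal A$ finite. It is an \textbf{SFT} if it is defined by finitely many forbidden patterns. A point is \textbf{periodic} if its orbit is finite. Let $L_N(X)$ be the set of restrictions of points of $X$ to $[1,N]^d$. The \textbf{entropy} of $X$ is
\[
h(X)=\lim_{N\to\infty} N^{-d}\log|L_N(X)|=\inf_N N^{-d}\log|L_N(X)|.
\]
A real number $h$ is \textbf{upper semicomputable} if the set of rationals $r>h$ is computably enumerable. The entropy of every nonempty SFT has this property~\cite{HM}.

\subsection{Block gluing}

\begin{definition}
A subshift $X$ is \textbf{block gluing with gap $g$} if for all $x,y\in X$ and all finite boxes $B,B'$ at $\ell^\infty$-distance greater than $g$, some $z\in X$ agrees with $x$ on $B$ and with $y$ on $B'$.
\end{definition}

Two boxes at distance greater than $1$ lie on opposite sides of a coordinate hyperplane. To prove block gluing with gap $1$ it therefore suffices to find, for all $x,y\in X$ and $j\in[d]$, a point that agrees with $x$ on $\{v_j<0\}$ and with $y$ on $\{v_j>0\}$. The next two facts are well known.

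\begin{proposition}\label{prop:upe}
Let $X$ be nonempty and block gluing with gap $1$. Then $X$ has UPE. If the language of $X$ is decidable, then $h(X)$ is computable.
\end{proposition}

\begin{proof}
Glue cubes into rows along $e_1$, then rows along $e_2$, and so on. This shows that patterns of $L_N(X)$ can be placed independently on the translates of $[1,N]^d$ by $(N+1)\ZZ^d$. Thus any two cylinders have an independence set of positive density, which implies UPE by~\cite{KL}. It also gives $(N+1)^{-d}\log|L_N(X)|\leq h(X)\leq N^{-d}\log|L_N(X)|$, and the second statement follows.
\end{proof}

\subsection{Tilings and finite-state conditions}

We use Wang tiles, which must have matching colours on common edges. A subshift of $\Gamma^\ZZ$ is \textbf{effective} if it is defined by a computably enumerable set of forbidden words.

\begin{theorem}[\cite{Ber}]\label{thm:berger}
Some finite tile set tiles $\ZZ^2$ but has no periodic tiling. It is undecidable whether a finite tile set tiles $\ZZ^2$.
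\end{theorem}

\begin{theorem}[\cite{AS,DRS}]\label{thm:simulation}
Let $Z\subset\Gamma^\ZZ$ be effective. There is a finite set of tiles labelled by $\Gamma$ such that labels are constant along the columns of any tiled rectangle, and the sequences of column labels of tilings of $\ZZ^2$ are exactly the points of $Z$.
\end{theorem}

A condition on words indexed by intervals is \textbf{finite-state} if the words satisfying it are the labels of the paths in some finite directed graph. Whenever we impose such a condition, we record the path as part of the data. The condition then becomes a nearest neighbour rule, and valid data restrict to valid data on subintervals.

\section{Wall partitions}\label{sec:walls}

\begin{definition}
A \textbf{wall partition} is a map $t\colon\ZZ^d\to\{0,1,\dots,d\}$, called the \textbf{type}, such that for all $v\in\ZZ^d$, distinct $j,k\in[d]$ and signs $\eps,\eps'$:
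\begin{enumerate}[(W1)]
\item If $t(v)\neq t(v+e_j)$, then one of these two types is $j$.
\item If $v$, $v+\eps e_j$ and $v+\eps'e_k$ have the same type $i\notin\{j,k\}$, then so does $v+\eps e_j+\eps'e_k$.
\end{enumerate}
\end{definition}

Join $v$ to $v+e_j$ when they have the same type and that type is not $j$. The connected components are the \textbf{pieces}. A piece of type $0$ is a \textbf{cell}. A piece of type $i\geq1$ is a \textbf{wall}, and it lies in a hyperplane orthogonal to $e_i$. For a piece $W$ of type $i$ we put $D(W)=[d]\setminus\{i\}$.

\begin{lemma}\label{lem:box}
Every piece $W$ is a box $\prod_k I_k(W)$. Let $j\in D(W)$, and suppose that $W$ is bounded in the direction $\eps e_j$, with face $F$ on that side. Then $F+\eps e_j$ lies in a single wall $W'$ of type $j$. In particular $I_k(W)\subset I_k(W')$ for every $k\neq j$.
\end{lemma}

\begin{proof}
Let $B$ be a maximal box contained in $W$. If $B\neq W$, some site $v$ of a face $F$ of $B$ is joined to a site $v+\eps e_j\notin B$. Applying (W2) repeatedly along $F$ gives $F+\eps e_j\subset W$, which contradicts maximality.

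Now let $F$ be as in the statement. A site of $F+\eps e_j$ cannot have the type of $W$, since it would then belong to $W$. So it has type $j$ by (W1). The set $F+\eps e_j$ is connected through directions other than $j$, hence lies in one wall.
\end{proof}

We call $W'$ a \textbf{successor} of $W$ in direction $j$ and write $W\to W'$. A \textbf{chain} is a finite sequence of such steps, possibly of length zero. The numbers $|I_k(W)|$ are the \textbf{sides} of $W$.

\begin{lemma}\label{lem:cut}
Let $t,t'$ be wall partitions and $j\in[d]$. The map equal to $t$ on $\{v_j<0\}$, to $j$ on $H=\{v_j=0\}$ and to $t'$ on $\{v_j>0\}$ is a wall partition. Its pieces are $H$ and the nonempty intersections of the pieces of $t$ and $t'$ with the respective half-spaces.
\end{lemma}

\begin{proof}
Only edges and unit squares that meet $H$ need checking, and those inside $H$ are constant. Any other such edge has direction $j$ and an endpoint of type $j$, so (W1) holds. Any other such square has $j$ among its directions, and any three of its corners include a site of type $j$, so (W2) is vacuous. The description of the pieces follows because pieces are boxes.
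\end{proof}

The following proposition is the geometric core of the paper.

\begin{proposition}\label{prop:growth}
Let $W$ be a piece, let $K\subset D(W)$ satisfy $|K|\leq d-3$, and let $M\geq2$. There is a chain from $W$, using only directions outside $K$, to a piece $V$ with $|I_k(V)|\geq M$ for some $k\notin K$.
\end{proposition}

\begin{proof}
Let $\mathcal W$ be the set of pieces reached from $W$ through directions outside $K$. Suppose that $|I_k(V)|<M$ for all $V\in\mathcal W$ and $k\notin K$. Then each $V\in\mathcal W$ has successors on both sides in each direction of $D(V)\setminus K$, and these belong to $\mathcal W$.

Among the pairs $V_0\in\mathcal W$, $k\in D(V_0)\setminus K$, choose one that maximizes $|I_k(V_0)|$. The set $E=[d]\setminus(K\cup\{k\})$ has at least two elements. Let $\mathcal V\subset\mathcal W$ be the set of pieces reached from $V_0$ through directions in $E$. None of them has type $k$. By Lemma~\ref{lem:box} and maximality, $I_k(V)=I_k(V_0)$ for all $V\in\mathcal V$.

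Let $H\in\mathcal W$ be the successor of $V_0$ on the side $+e_k$. We claim that $H$ is the successor on that side of every $V\in\mathcal V$. Assume this for $V$, and let $V\to V'$ in a direction $j\in E$. Choose $v\in V$ with $v_k=\max I_k(V_0)$ and with a neighbour $v'=v\pm e_j$ in $V'$. Then $v+e_k\in H$, while $v'+e_k$ lies in the successor of $V'$ on the side $+e_k$. These two sites have type $k$ and are adjacent in direction $j\neq k$. They lie in the same wall, which proves the claim.

Fix $j\in E$. By the claim, every $I_j(V)$ with $V\in\mathcal V$ is contained in the finite interval $I_j(H)$. Choose $V\in\mathcal V$ that maximizes $\max I_j(V)$. If $V$ has type $j$, replace it by a successor in a direction of $E\setminus\{j\}$; this successor is again a maximizer, and its type is not $j$. Now $V$ has a successor on the side $+e_j$. It belongs to $\mathcal V$ and reaches further in direction $j$, a contradiction.
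\end{proof}

\begin{corollary}\label{cor:large}
For every $M$, every wall partition has a piece with $d-2$ sides of length at least $M$.
\end{corollary}

\begin{proof}
Start with $K=\varnothing$ and apply Proposition~\ref{prop:growth} repeatedly, each time adding the new direction to $K$. By Lemma~\ref{lem:box} the sides in $K$ do not shrink.
\end{proof}

\begin{remark}\label{rem:sharp}
The number $d-2$ is optimal. Let $t(v)=1$ if $v_1+v_2$ is even and $t(v)=2$ otherwise. This is a wall partition whose pieces are the translates of $\{0\}^2\times\ZZ^{d-2}$.
\end{remark}

\section{A block gluing $\ZZ^4$-SFT without periodic points}

Let $\tau$ be a finite tile set and $d\geq4$. We define the \textbf{Wall Shift} $X_\tau$. A site $v$ carries a type $t(v)\in[d]$ and, for each pair $k<l$ in $[d]\setminus\{t(v)\}$, a tile $\tau_{kl}(v)\in\tau$. There are two rules.
\begin{enumerate}
\item (Partition) The map $t$ is a wall partition.
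\item (Tiling) If $v$ and $v+e_k$ lie in the same wall, then $\tau_{kl}(v)$ and $\tau_{kl}(v+e_k)$ match horizontally. If $v$ and $v+e_l$ lie in the same wall, then $\tau_{kl}(v)$ and $\tau_{kl}(v+e_l)$ match vertically.
\end{enumerate}
Both rules are local, so $X_\tau$ is an SFT.

\begin{theorem}\label{thm:wall}
The Wall Shift $X_\tau$ is block gluing with gap $1$. It is nonempty if and only if $\tau$ tiles $\ZZ^2$. It has a periodic point if and only if $\tau$ has a periodic tiling.
\end{theorem}

\begin{proof}
Let $\omega$ be a tiling of $\ZZ^2$. A hyperplane $\{v_j=s\}$ becomes a valid wall if we give it type $j$ and set $\tau_{kl}(v)=\omega(v_k,v_l)$. Stacking such walls gives a point of $X_\tau$, which is periodic if $\omega$ is.

Conversely, let $x\in X_\tau$. Since $d-2\geq2$, Corollary~\ref{cor:large} shows that $\tau$ tiles arbitrarily large squares, and hence tiles $\ZZ^2$. Suppose that $x$ is fixed by $P\ZZ^d$, and take a wall $W$ whose sides in directions $k<l$ exceed $P$. The translates of $W$ by $Pe_k$ and $Pe_l$ are walls that meet $W$, so they equal $W$. Thus $W$ contains a whole plane, on which $\tau_{kl}$ is a periodic tiling.

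Finally, let $x,y\in X_\tau$ and $j\in[d]$. We have just seen that a tiling $\omega$ exists. Take $x$ on $\{v_j<0\}$, $y$ on $\{v_j>0\}$, and the wall built from $\omega$ on $\{v_j=0\}$. By Lemma~\ref{lem:cut} the result lies in $X_\tau$.
\end{proof}

Together with Theorem~\ref{thm:berger} this gives two corollaries.

\begin{corollary}\label{cor:aperiodic}
For every $d\geq4$ there is a nonempty $\ZZ^d$-SFT which is block gluing with gap $1$ and has no periodic points.
\end{corollary}

\begin{corollary}
For $d\geq4$, no algorithm decides whether a $\ZZ^d$-SFT is empty, even under the promise that it is block gluing with gap $1$.
\end{corollary}

\section{Comparing rulers}\label{sec:rulers}

To prescribe the entropy, each piece will carry an approximation of a real number and hand it to its successors. This section builds the two-dimensional device that compares two such numbers. It must have an exact threshold: a rectangle whose shorter side is at least $T_n$ forces a comparison of $n$ digits, while a rectangle whose shorter side is less than $T_{n+1}$ can ignore all later digits. The first property keeps errors from accumulating along a chain. The second is what allows gluing.

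\subsection{Rulers}

Let $\Sigma=\{1,2\}\times\{0,\dots,8\}$. The two coordinates of a letter are its \textbf{position} and its \textbf{digit}. Let $a\colon I\to\Sigma$ be a word on an interval. A \textbf{list} is a subset $L\subset I$ read in increasing order, and $[L]$ denotes its convex hull in $\ZZ$.

A \textbf{marking} of $L$ declares some of its elements to be \textbf{stars}. We require that, writing $*$ for each star and the position for every other element, one reads a subword of $\cdots12{*}12{*}\cdots$. A list with at least three elements has at most one marking. Indeed, two different markings would put their stars in different classes modulo $3$ of the list, and would assign different positions to the third class.

For a marked list $L$, let $L^\circ$ be the set of elements that are not stars. A \textbf{reduction} of $L$ is a set of stars that contains every star except possibly the first and the last element of $L$. Let $L^*$ be the smallest reduction. If $3\leq|L|<\infty$, then
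\begin{equation}\label{eq:size}
\lfloor(|L|-2)/3\rfloor\leq|L^*|\leq|L|/3,
\end{equation}
and the lower bound is attained by one of the three possible placements of the stars.

\begin{lemma}\label{lem:sublist}
Let $S$ be a marked list with a reduction $S'$, and let $L$ satisfy $|L|\geq3$ and $S\cap[L]=L$. Then the marking of $S$ restricts to the unique marking of $L$, and $S'\cap[L^*]=L^*$.
\end{lemma}

\begin{proof}
The list $L$ consists of consecutive elements of $S$. A star that is neither first nor last in $L$ is neither first nor last in $S$, so $L^*\subset S'$. Every star of $S$ in $[L^*]$ belongs to $L^*$.
\end{proof}

Put $T_n=4\cdot3^{n-1}-1$ for $n\geq1$, so that $T_1=3$ and $T_{n+1}=3T_n+2$. Put $T_0=1$.

\begin{definition}
Let $n\geq1$, let $a\colon I\to\Sigma$ with $|I|\geq T_n$, and put $I_1=I$ and $I_{m+1}=I_m^*$. The word $a$ is an \textbf{$n$-ruler} if, for each $m\leq n$, the list $I_m$ has a marking and all elements of $I_m^\circ$ have the same digit $c_m$. The elements of $I_m^\circ$ have \textbf{level} $m$. We write
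\[
\val_n(a)=\sum_{m=1}^n c_m9^{-m}.
\]
An \textbf{$\infty$-ruler} is a word that is an $n$-ruler for every $n$.
\end{definition}

By~\eqref{eq:size} we have $|I_m|\geq3$ for $m\leq n$, so the markings, levels and digits are well defined. We will use the following facts.
\begin{enumerate}[(R1)]
\item Every element of $[I_m]\setminus I_m$ has a level smaller than $m$. This holds because a star omitted from $I_{s+1}$ is an end of $I_s$, and so lies outside $[I_{s+1}]$.
\item A subword of length at least $T_n$ of an $n$-ruler is an $n$-ruler with the same value. This follows from Lemma~\ref{lem:sublist} by induction.
\item If $T_n\leq|J|<T_{n+1}$, there is an $n$-ruler on $J$ with any prescribed digits and with $|J_{n+1}|\leq2$. To build it, place the stars at each stage so as to attain the lower bound in~\eqref{eq:size}.
\end{enumerate}
For $\alpha\in[0,1)$, let $\alpha_n=9^{-n}\lfloor9^n\alpha\rfloor$ and let $c_1,c_2,\dots$ be the corresponding digits in base $9$. The \textbf{standard ruler} $r_\alpha\colon\ZZ\to\Sigma$ is given by $r_\alpha(3^{m-1}u)=(u\bmod3,c_m)$ for $3\nmid u$, and $r_\alpha(0)=(1,0)$. It is an $\infty$-ruler with $\val_n(r_\alpha)=\alpha_n$.

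\subsection{Comparisons}

Let $a\colon I\to\Sigma$ and $b\colon J\to\Sigma$ be words. We view the elements of $I$ as the columns of $I\times J$ and those of $J$ as its rows, and call both \textbf{lines}. Each line has the letter given by $a$ or $b$.

\begin{definition}
An \textbf{increasing comparison} of $a$ with $b$ may be \textbf{void}, which is allowed only if $|J|\leq2$. Otherwise it consists of:
\begin{itemize}
\item markings of $I$ and $J$, whose non-stars are called \textbf{ground} lines;
\item a set of \textbf{active} lines, which includes the ground lines;
\item for each active line $\ell$, a \textbf{record} made of two digits $\gamma,\gamma'$ and two flags, \textbf{tight} and \textbf{final};
\item for each active line $\ell$, lists $S_0(\ell),\dots,S_3(\ell)$ of lines perpendicular to $\ell$.
\end{itemize}
Each active line $\ell$ must obey the following rules. The markings they mention are part of the data.
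\begin{enumerate}[(C1)]
\item $S_1(\ell)$ is marked and $S_2(\ell)$ is a reduction of it. If $\ell$ is ground, then $S_0(\ell)$ is empty and $S_1(\ell)$ contains all perpendicular lines. Otherwise $S_0(\ell)$ is marked and $S_1(\ell)$ is a reduction of it.
\item If $\ell$ is not final, then $S_2(\ell)$ is marked and $S_3(\ell)$ is a reduction of it. If $\ell$ is final, then $S_3(\ell)$ is empty and we set $S_2^\circ(\ell)=\varnothing$. A final column has $|S_2(\ell)|\leq2$.
\item Every $\ell'\in S_1^\circ(\ell)$ is active and has the same record as $\ell$.
\item Every $\ell'\in S_2^\circ(\ell)$ is active and has $\ell\in S_0^\circ(\ell')$. Every active $\ell'\in S_3(\ell)$ has $\ell\notin S_0(\ell')$.
\item The digit of $\ell$ is $\gamma$ if $\ell$ is a column, and $\gamma'$ if it is a row. Ground lines are tight. A tight line has $\gamma\leq\gamma'$. If $\ell$ is tight and $\gamma=\gamma'$, then every line in $S_2^\circ(\ell)$ is tight.
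\end{enumerate}
A \textbf{decreasing comparison} is defined in the same way, with $\gamma\geq\gamma'$ in (C5). A crossing $(x,y)$ of active lines is a \textbf{tie} if $y\in S_1^\circ(x)$ and $x\in S_1^\circ(y)$.
\end{definition}

The intended meaning is that a line of level $m$ sees the perpendicular lists of indices $m-1$, $m$, $m+1$ and $m+2$.

A comparison is encoded by an array on $I\times J$ over a fixed finite alphabet. At $(x,y)$ we store the letters, flags and records of both lines, and whether each line is an element, or a star, of each list of the other. Every rule is then either a condition on a single entry or a finite-state condition along the rows or columns. So comparisons are defined by nearest neighbour rules, and they restrict to subrectangles.

We state the next two lemmas for increasing comparisons. They hold for decreasing ones with the inequalities between values reversed.

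\begin{lemma}\label{lem:sound}
Suppose that $|I|,|J|\geq T_n$ with $n\geq1$, and that an increasing comparison of $a$ with $b$ is given. Then $a$ and $b$ are $n$-rulers and $\val_n(a)\leq\val_n(b)$. Moreover, if $m\leq n$, $(x,y)\in I_m\times J_m$ and one of $x,y$ has level $m$, then $(x,y)$ is a tie exactly when both have level $m$.
\end{lemma}

\begin{proof}
The comparison is not void, since $|J|\geq3$. For a given line, write $L_m$ for whichever of $I_m,J_m$ is perpendicular to it. We prove by induction on $m\leq n$ that $I_m$ and $J_m$ have markings, and that every line $\ell$ of level $m$ is active and satisfies
\begin{equation}\label{eq:sees}
S_1(\ell)\cap[L_m]=L_m.
\end{equation}
For $m=1$ this is the rule for ground lines.

Assume the statement for $m$, and let $\ell$ have level $m$. Lemma~\ref{lem:sublist} gives
\[
S_1^\circ(\ell)\cap L_m=L_m^\circ\qquad\text{and}\qquad S_2(\ell)\cap[L_{m+1}]=L_{m+1}.
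\]
The first equality proves the assertion about ties. By (C3) it also shows that all lines of level $m$ have the same record. Hence the columns of level $m$ share a digit, and so do the rows.

Suppose that $m<n$. Then $|J_{m+1}|\geq3$, so by (C2) the columns of level $m$ are not final. Therefore no line of level $m$ is final. Applying Lemma~\ref{lem:sublist} to $S_2(\ell)$, we see that $L_{m+1}$ has a marking and that
\begin{equation}\label{eq:above}
L_{m+1}^\circ\subset S_2^\circ(\ell),\qquad L_{m+2}\subset S_3(\ell).
\end{equation}

Now let $\ell'$ have level $m+1$, and let $L_m$ and $L_{m+1}$ refer to $\ell'$. By~\eqref{eq:above} and (C4), $\ell'$ is active and $L_m^\circ\subset S_0^\circ(\ell')$. In particular $\ell'$ is not ground. A line $\ell''\in[L_m]\setminus L_m$ has level less than $m$ by (R1). So $\ell'\in S_3(\ell'')$ by~\eqref{eq:above} at that earlier level, and $\ell''\notin S_0(\ell')$ by (C4). Thus
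\[
S_0(\ell')\cap[L_m]\subset L_m.
\]
An element of $L_{m+1}$ is preceded and followed in $L_m$ by lines of level $m$. These have positions $2$ and $1$ and belong to $S_0^\circ(\ell')$. The marking of $S_0(\ell')$ needs a star between them, and our element is the only candidate. It is therefore a star of $S_0(\ell')$ that is neither first nor last, so it lies in $S_1(\ell')$. The other elements of $L_m\cap[L_{m+1}]$ have level $m$ and are not stars of $S_0(\ell')$. This proves~\eqref{eq:sees} for $\ell'$ and completes the induction.

Finally, by (C5) and~\eqref{eq:above}, the lines of level $m$ are tight whenever the first $m-1$ digits of $a$ and $b$ agree. So $a$ has the smaller digit at the first disagreement, and $\val_n(a)\leq\val_n(b)$.
\end{proof}

\begin{lemma}\label{lem:complete}
An increasing comparison of $a$ with $b$ exists in each of the following cases.
\begin{enumerate}[(i)]
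\item $a$ and $b$ are $n$-rulers, $\val_n(a)\leq\val_n(b)$ and $|J_{n+1}|\leq2$.
\item $a$ and $b$ are $\infty$-rulers and $\val_n(a)\leq\val_n(b)$ for every $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (ii) put $n=\infty$. Declare a line active if it has a finite level $m\leq n$. Its record consists of the $m$-th digits of $a$ and $b$. It is tight if the earlier digits agree, and final if $m=n$. Put $S_s(\ell)=L_{m-1+s}$ for $s=0,\dots,3$, except that $S_0(\ell)$ is empty when $m=1$ and $S_3(\ell)$ is empty when $m=n$. Then $S_0^\circ(\ell)$, $S_1^\circ(\ell)$ and $S_2^\circ(\ell)$ are the active perpendicular lines of levels $m-1$, $m$ and $m+1$. An active line $\ell'\in S_3(\ell)$ has level at least $m+2$, so $S_0(\ell')$ contains no line of level $m$. Rules (C1)--(C5) follow.
\end{proof}

The entropy will be carried by the ties. We need to count them up to an error of the order of the perimeter.

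\begin{lemma}\label{lem:ties}
Let $I,J$ be finite, let $T_n\leq\min(|I|,|J|)<T_{n+1}$ with $n\geq0$, and put $\val_0=0$. In any comparison of $a$ with $b$, the sum over all ties $(x,y)$ of the digit of $x$ is at most
\[
4\val_n(a)\,|I||J|+100(|I|+|J|).
\]
\end{lemma}

\begin{proof}
Put $p=|I|+|J|$. By~\eqref{eq:size}, $|I_m|\leq3^{1-m}|I|$, so there are at most $2\cdot3^{-m}|I|+1$ columns of level $m$. The same holds for rows. Hence the ties between lines of the same level $m\leq n$ contribute at most
\[
\sum_{m\leq n}c_m(2\cdot3^{-m}|I|+1)(2\cdot3^{-m}|J|+1)\leq4\val_n(a)|I||J|+16p.
\]
By Lemma~\ref{lem:sound}, any other tie in $(I_m\times J_m)\setminus(I_{m+1}\times J_{m+1})$, with $m\leq n$, involves an end of $I_m$ or of $J_m$. There are at most $\sum_m2(|I_m|+|J_m|)\leq3p$ of these. The remaining ties lie in $I_{n+1}\times J_{n+1}$. This set has at most $9^{-n}|I||J|\leq4p$ elements, because the shorter side is less than $4\cdot3^n$. Digits are at most $8$, so the total error is at most $72p$.
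\end{proof}

\section{Block gluing SFTs with prescribed entropy}

\begin{theorem}\label{thm:entropy}
For every $d\geq5$ there is a constant $h_0$ such that a number $h\geq h_0$ is the entropy of a block gluing $\ZZ^d$-SFT if and only if $h$ is upper semicomputable. The SFT can be chosen with gap $1$ and without periodic points.
\end{theorem}

We first fix one tile set that can test a ruler against any upper semicomputable number. Using a single tile set is what makes $h_0$ independent of $h$.

Let $\alpha^{(1)},\alpha^{(2)},\dots$ be a list of all upper semicomputable numbers in $[0,1]$ such that the set of pairs $(i,r)$, with $r$ rational and $r>\alpha^{(i)}$, is computably enumerable. Define $Z\subset(\Sigma\times\{0,1\})^\ZZ$ by forbidding every finite word $(u,f)$ such that, for some $i$ and $n$, the word $f$ contains $10^i1$ and $u$ contains an $n$-ruler with $\val_n>\alpha^{(i)}$. This subshift is effective. Let $\kappa$ be the tile set given for it by Theorem~\ref{thm:simulation}.

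Fix $i$ with $\alpha=\alpha^{(i)}<1$. A \textbf{test} of a word $a\colon I\to\Sigma$ on $I\times J$ is a $\kappa$-tiling of $I\times J$ with column labels $(a,f)$, where $f$ is a subword of $\cdots10^i10^i\cdots$. The condition on $f$ only forbids finitely many words and needs no new symbols. By (R2), the standard ruler $r_\alpha$ has a test on $\ZZ^2$.

\begin{claim}\label{claim:test}
For every $n$ there is $M$ such that, if an $n$-ruler $a$ has a test on a rectangle with both sides at least $M$, then $\val_n(a)\leq\alpha$.
\end{claim}

\begin{proof}
Otherwise there are tests of $n$-rulers with $\val_n>\alpha$ on arbitrarily large squares. Centre these squares at the origin and pass to a limit. By (R2), the resulting point of $Z$ contains an $n$-ruler with $\val_n>\alpha$. It also contains $10^i1$, which is a contradiction.
\end{proof}

Let $d\geq5$ and let $q\geq1$ be an integer. A point of the \textbf{Ruler Shift} $X=X(q,i)$ consists of the following data.
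\begin{enumerate}
\item (Partition) A wall partition, in which cells are allowed.
\item (Rulers) For every piece $W$ and $k\in D(W)$, a word $a^W_k\colon I_k(W)\to\Sigma$. For every ordered pair of distinct $k,l\in D(W)$, an increasing comparison of $a_k^W$ with $a_l^W$, and a test of $a_k^W$ on $I_k(W)\times I_l(W)$.
\item (Junctions) For every step $W\to W'$, in direction $j$ say, and every two-element subset of $D(W)\setminus\{j\}$:
\begin{itemize}
\item an ordering $(k,l)$ of this subset and a word $b\colon I_l(W)\to\Sigma$;
\item an increasing comparison of $a_k^W$ with $b$;
\item a decreasing comparison of $a_k^{W'}|_{I_k(W)}$ with $b$.
\end{itemize}
\item (Free symbols) At every site $v$ of a cell $W$, an element of $\{1,\dots,2^{c(v)}q\}$. Here $c(v)$ is the digit of $a_1^W(v_1)$ if $(v_1,v_2)$ is a tie in the comparison of $a_1^W$ with $a_2^W$, and $c(v)=0$ otherwise.
\end{enumerate}

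The data in item 2 are stored at all sites of $W$. Each component is a function of at most two coordinates and is constant in the other directions. The data in item 3 are stored in the same way at the sites of $W'$ that face $W$. For this purpose each wall site has one slot for each of its two sides, and a slot that faces a parallel wall is unconstrained. Pieces and their faces are boxes, so all of this is enforced by local rules, and $X$ is an SFT.

We call items 1--3 the \textbf{skeleton}. The alphabet of the skeleton depends only on $d$.

Any box of the form $\ZZ^d$ or $\{v_j=0\}$ can be equipped with the data of item 2 by using $r_\alpha$ in every direction, together with the comparisons from Lemma~\ref{lem:complete}(ii). We call these the \textbf{standard data}. In particular $X$ contains points that consist of a single cell.

Call a direction $k\in D(W)$ \textbf{$n$-long} for $W$ if $|I_k(W)|\geq T_n$. If $W$ has at least two $n$-long directions, Lemma~\ref{lem:sound}, applied in both orders, shows that its words in these directions are $n$-rulers with a common value. We denote this value by $\val_n(W)$.

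\begin{claim}\label{claim:honest}
In every point of $X$, every piece $W$ with two $n$-long directions satisfies $\val_n(W)\leq\alpha_n$.
\end{claim}

\begin{proof}
Let $V\to V'$ be a step in direction $j$, and suppose that $V$ has two $n$-long directions other than $j$. These are also $n$-long for $V'$. Lemma~\ref{lem:sound} and (R2), applied to the junction, give
\[
\val_n(V)\leq\val_n(b)\leq\val_n(V').
\]

Take $M\geq T_n$ as in Claim~\ref{claim:test}, and let $k_1,k_2$ be $n$-long for $W$. Since $d\geq5$, Proposition~\ref{prop:growth} applies with $K=\{k_1,k_2\}$. It leads to a piece whose side in some direction $k_3\notin K$ is at least $M$. Apply the proposition again from that piece, with $K=\{k_1,k_3\}$. We reach a piece $V$ with two sides at least $M$. At every step the two directions of $K$ are $n$-long and differ from the direction of the step. Hence $\val_n(W)\leq\val_n(V)\leq\alpha$. As $\val_n(W)$ is a multiple of $9^{-n}$, the claim follows.
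\end{proof}

\begin{claim}\label{claim:glue}
The Ruler Shift is block gluing with gap $1$.
\end{claim}

\begin{proof}
Let $x,y\in X$ and $j\in[d]$. Keep $x$ on $\{v_j<0\}$ and $y$ on $\{v_j>0\}$, and make $H=\{v_j=0\}$ a wall with the standard data. By Lemma~\ref{lem:cut} this is a wall partition. Comparisons and tests restrict to subrectangles, so all retained data are still valid. It remains to fill in the junctions $W\to H$, which are stored on $H$.

Fix such a $W$ and two directions of $D(W)\setminus\{j\}$. Order them so that $|I_l(W)|\leq|I_k(W)|$. These two intervals and their words are unchanged from $x$ or $y$, so Claim~\ref{claim:honest} applies to them. There are three cases.

\textbf{Case 1:} $|I_l(W)|\leq2$. Choose any $b$ and let both comparisons be void.

\textbf{Case 2:} $T_n\leq|I_l(W)|<T_{n+1}$ for some $n\geq1$. Then $a_k^W$ is an $n$-ruler of value at most $\alpha_n$. By (R2), the restriction of $a_k^H$ to $I_k(W)$ is an $n$-ruler of value $\alpha_n$. By (R3), there is an $n$-ruler $b$ on $J=I_l(W)$ with value $\alpha_n$ and $|J_{n+1}|\leq2$. Lemma~\ref{lem:complete}(i) provides both comparisons.

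\textbf{Case 3:} $I_l(W)$ is infinite. Then $a_k^W$ is an $\infty$-ruler with $\val_n(a_k^W)\leq\alpha_n$ for all $n$. Take $b=r_\alpha|_{I_l(W)}$ and use Lemma~\ref{lem:complete}(ii).
\end{proof}

\begin{claim}\label{claim:noperiod}
The Ruler Shift has no periodic points.
\end{claim}

\begin{proof}
Suppose that a point is fixed by $P\ZZ^d$. As in the proof of Theorem~\ref{thm:wall}, some piece contains a whole coordinate plane. Its word in one of these two directions is an $\infty$-ruler on $I=\ZZ$ with period $P$. Each list $I_m$ is a coset of $3^{m-1}\ZZ$. By uniqueness of markings it is invariant under translation by $P$. Thus $3^{m-1}$ divides $P$ for every $m$, which is absurd.
\end{proof}

\begin{claim}\label{claim:entropy}
There is $q_0$, depending only on $d$, such that $h(X)=\log q+4\alpha\log2$ whenever $q\geq q_0$.
\end{claim}

\begin{proof}
Put $h=\log q+4\alpha\log2$. In a single cell with the standard data, the ties of level $m$ have density $4\cdot9^{-m}$. So $c(v)$ has average $4\alpha$, and the free symbols show that $h(X)\geq h$.

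For the other inequality, let $Q=[1,N]^d$, and let $\partial Q$ be the set of sites of $Q$ with a neighbour outside $Q$. We count the patterns on $Q$ that have exactly $w$ wall sites.

\medskip
\textbf{Step 1: the skeleton.} Let $E$ be the set of wall sites in $Q$. If $v\in E$ and $j\neq t(v)$, then $v+e_j$ is a wall site by (W1). Repeating this move leads from any site of $E$ to $\partial Q$, so $E\cup\partial Q$ is connected. This set is traced by a walk of length $2(w+|\partial Q|)$ from a corner of $Q$. Hence there are at most $(2d)^{2(w+|\partial Q|)}$ possibilities for it.

Inside a cell, each component of the skeleton is constant in some direction. The skeleton on $Q$ is therefore determined by the set $E\cup\partial Q$ and by the symbols on this set and its neighbours in $Q$. So there are at most $C^{w+|\partial Q|}$ skeleton patterns, where $C$ depends only on $d$.

\medskip
\textbf{Step 2: the free symbols.} Let $B$ be a nonempty intersection of a cell with $Q$, and let $s_1,\dots,s_d$ be its sides. Restrict the comparison of $a_1$ with $a_2$ to $B$ and apply Lemma~\ref{lem:ties}. By (R2) and Claim~\ref{claim:honest}, the value that appears there is at most $\alpha$. Thus
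\[
\sum_{v\in B}c(v)\leq4\alpha|B|+100\Big(\frac{|B|}{s_1}+\frac{|B|}{s_2}\Big).
\]
The number $|B|/s_k$ is the size of the lower face of $B$ in direction $k$. For $v$ in this face, $v-e_k$ lies in $E$ or outside $Q$. Summing over all $B$ gives $\sum_B|B|/s_k\leq w+N^{d-1}$. So, given the skeleton, the free symbols can be chosen in at most
\[
e^{h(N^d-w)}\,2^{200(w+N^{d-1})}
\]
ways.

\medskip
\textbf{Step 3: summation.} Since $e^h\geq q$, the two steps give
\[
|L_N(X)|\leq e^{hN^d}\,C^{|\partial Q|}\,2^{200N^{d-1}}\sum_{w\geq0}\Big(\frac{2^{200}C}{q}\Big)^w.
\]
For $q\geq q_0:=\lceil2^{201}C\rceil$ the series is at most $2$. As $|\partial Q|\leq2dN^{d-1}$, we conclude that $h(X)\leq h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
The entropy of every nonempty SFT is upper semicomputable. Conversely, put $h_0=\log q_0$ and let $h\geq h_0$ be upper semicomputable. Let $q=\lfloor e^h\rfloor\geq q_0$. The number $\alpha=(h-\log q)/(4\log2)$ is upper semicomputable and lies in $[0,1)$, so $\alpha=\alpha^{(i)}$ for some $i$. By Claims~\ref{claim:glue}, \ref{claim:noperiod} and~\ref{claim:entropy}, the Ruler Shift $X(q,i)$ is block gluing with gap $1$, has no periodic points, and has entropy $h$.
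\end{proof}

\begin{corollary}
For every $d\geq5$ there is a block gluing $\ZZ^d$-SFT which has UPE, no periodic points, noncomputable entropy and undecidable language.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:entropy} to an upper semicomputable number $h\geq h_0$ that is not computable, and use Proposition~\ref{prop:upe}.
\end{proof}

Remark~\ref{rem:sharp} shows that in dimension three a periodic wall partition may consist of lines, which cannot carry a two-dimensional tiling. The restriction $h\geq h_0$ is needed in our proof because the walls carry entropy of their own.

\begin{question}
Is there a nonempty block gluing $\ZZ^3$-SFT without periodic points?
\end{question}

\begin{question}
For $d\geq3$, is every positive upper semicomputable number the entropy of a block gluing $\ZZ^d$-SFT?
\end{question}

\end{document}
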